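\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\RKK}{\operatorname{RKK}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
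\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title{Limit Sets and the K-homology of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the $\gamma$-element of a hyperbolic group acts as the identity on the K-homology of each of its reduced cross-product algebras, and more generally on their KK-groups with nuclear second argument. This is the K-homological counterpart of the Baum-Connes conjecture with coefficients. It computes the K-homology of the reduced group $C^*$-algebra, even when the group has property (T), and determines which classes come from K-cycles on the limit set. We also show that all classes are finitely summable, with a common degree of summability. This solves two problems of Emerson and Nica.
\end{abstract}
\maketitle

\section{Introduction} \label{intro}

If $\Gamma$ is a Gromov-hyperbolic group then it acts on its boundary $\Lambda$. When $\Gamma$ is a convex-cocompact Kleinian group, $\Lambda$ is the limit set, and we use this name in general. Extending work of Connes and Sullivan \cite[Chapter IV.3]{Connes}, Lott constructed K-cycles for $C(\Lambda) \rtimes \Gamma$ in the Kleinian case, from M\"obius-invariant Sobolev spaces of differential forms \cite{Lott}. He remarked that such cycles should be expressible in terms of the group alone. Emerson and Nica later constructed K-cycles on the limit set of an arbitrary nonelementary hyperbolic group \cite{EN}.

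A K-cycle on the limit set restricts to a K-cycle for the reduced group $C^*$-algebra $C^*_r\Gamma$. One can ask how much of the K-homology $\K^*(C^*_r\Gamma)$ is obtained in this way and, to begin with, what this group is. The difficulty is measured by the idempotent $\gamma \in \KK^\Gamma_0(\C;\C)$ of Kasparov and Skandalis \cite{KS}. It splits $\K^*(C^*_r\Gamma)$ into two summands. The first is computable by topology and contains all classes that come from $\Lambda$. The second vanishes if $\Gamma$ has the Haagerup property, as Kleinian groups do, because then $\gamma = 1$ \cite{HK}. If $\Gamma$ is infinite and has property (T) then $\gamma \neq 1$, and by an argument of Skandalis its image in $\KK(C^*_r\Gamma; C^*_r\Gamma)$ also differs from $1$ \cite{Skandalis}. Emerson and Nica asked whether $\gamma$ nevertheless acts as the identity on $\K^*(C^*_r\Gamma)$, and suggested that the answer might be negative \cite[Section 1]{EN}. The same issue arises for cross-products in \cite{DGL}.

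Our main result, Theorem \ref{main}, gives a positive answer with arbitrary coefficients. {\em If $\Gamma$ is a hyperbolic group, $A$ is a separable $\Gamma$-$C^*$-algebra and $B$ is a separable nuclear $C^*$-algebra then $\gamma$ acts as the identity on $\KK_*(A \rtimes_r \Gamma; B)$, and}
\begin{equation}
\KK_*(A \rtimes_r \Gamma; B) \: \cong \: \RKK^\Gamma_*(\underline{E}\Gamma; A; B).
\end{equation}
By Skandalis' result, the nuclearity of $B$ cannot be dropped. For torsion-free $\Gamma$ we obtain
\begin{equation}
\K^*(C^*_r\Gamma) \: \cong \: \K^*(B\Gamma).
\end{equation}
As far as we know, the left-hand side had not been computed for any infinite group with property (T). It follows that a class comes from the limit set unless an Euler characteristic obstructs this, and that the universal coefficient theorem holds for $C^*_r\Gamma$ against every nuclear algebra.

The corresponding statement in K-theory is the Baum-Connes conjecture with coefficients, which Lafforgue proved for hyperbolic groups \cite{Lafforgue}. He joined $\gamma$ to $1$ through Hilbert space representations of small exponential growth. That suffices for a K-theory class, which can be approximated by a finitely supported element. A K-cycle, on the other hand, involves a representation of the whole $C^*$-algebra, and twisting it by an unbounded representation of $\Gamma$ does not give another one. We join $\gamma$ to $1$ through {\em uniformly bounded} representations, as Julg had proposed to do for $\operatorname{Sp}(n,1)$ \cite{Julg} using the representations of Cowling \cite{Cowling}. We then show that such a homotopy acts on K-homology.

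For a Lie group of rank one, these representations live on Sobolev spaces of the sphere-at-infinity, of order up to half of its homogeneous dimension. On a general limit set the metric only provides Sobolev spaces of small order; see \cite{BS} for the resulting representations. The first part of the paper supplies a notion of higher smoothness. In Section \ref{splines} we observe that Mineyev's flow \cite{Mineyev}, together with Cannon's finiteness of cone types \cite{Cannon}, gives H\"older functions that behave like splines: all of their blowups lie in one finite-dimensional space. In Section \ref{smooth} we generate from them a contractible complex of smooth cochains and prove a Taylor theorem for it, to any order.

In Section \ref{sobolev} we use the Taylor polynomials to define a family of Sobolev complexes, on which $\Gamma$ acts with uniformly bounded norm. In Section \ref{cycles} we turn this family into a homotopy of K-cycles. The plan of conjugating the Rips complex by the exponential of a smoothed distance is that of \cite{Lafforgue}, and goes back to \cite{JV,PS} in the case of trees. The norms are different from those of \cite{Lafforgue}. They are modeled on the description of Besov spaces by local polynomial approximation \cite{DP}.

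In Section \ref{cb} we use Haagerup's similarity theorem \cite{Haagerup} to show that $\KK_*(\cdot\,; B)$, for nuclear $B$, is functorial under completely bounded homomorphisms that need not preserve adjoints. Section \ref{khom} contains the main theorem and its corollaries.

Emerson and Nica posed two further problems. One, on the finite summability of $\gamma$, was solved by Cabrera and Puschnigg \cite{CP}. The other asks whether there is a $p$ such that all classes in $\K^*(C^*_r\Gamma)$ are $p$-summable over $\C\Gamma$. In Section \ref{summ} we show that this is so for every hyperbolic group.

\section{Splines on a hyperbolic group} \label{splines}

In this section we construct a partition of unity, a contraction of the Rips complex and a smoothed distance function. Each of them has only a finite-dimensional space of local forms. For background on hyperbolic groups, we refer to \cite{BH}.

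\subsection{Shadows and cochains}

Let $\Gamma$ be an infinite hyperbolic group with a left-invariant word metric $|x-y|$ and closed balls $B(z,r)$. Put $|x| = |x-e|$ and $(x|y)_o = \frac12(|o-x|+|o-y|-|x-y|)$. Fix an integer $\delta \ge 1$ such that
\[
(x|y)_o \: \ge \: \min\{(x|z)_o, (z|y)_o\} - \delta
\]
for all points, and fix $v > 0$ such that $\# B(e,r) \le e^{vr}$. We write $y \in [o,x]$ if $(o|x)_y = 0$. The letters $R$ and $r$ denote nonnegative integers. The set $\{w : (o|x)_w \le R\}$ lies in a bounded neighborhood of a geodesic. Hence it meets each sphere centered at one of its points in at most $C_R$ points.

The {\em shadow} of $z$, as seen from $o$, is
\[
\Sh_R(o,z) \: = \: \{x : (o|x)_z \le R\} \: = \: \{x : (x|z)_o \ge |o-z| - R\}.
\]
Its $r$-neighborhood lies in $\Sh_{R+r}(o,z)$. The hyperbolicity inequality gives
\begin{align}
\Sh_R(o,z) & \subset \Sh_{R+\delta}(o',z) && \text{if } (o|o')_z > R+\delta, \label{sh1} \\
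\Sh_R(o,z) & \subset \Sh_\delta(o,z') \cap \Sh_R(z',z) && \text{if } z' \in [o,z], \ |z-z'| \ge R. \label{sh2}
\end{align}

Fix an integer $L > 6\delta$ so large that the Rips complex $\cR$, whose simplices are the subsets of $\Gamma$ of diameter at most $L$, is contractible. The {\em $R$-type} of a pair $(o,z)$ consists of the function $x \mapsto \min\{(o|zx)_z, R+1\}$ and the residue of $|o-z|$ modulo $L$. Up to translation by $z$, it determines the set $\Sh_R(o,z)$ and the function $|o-\cdot\,| - |o-z|$ on that set. The next lemma is a form of Cannon's theorem \cite{Cannon}.

\begin{lemma} \label{types}
For each $R$ there are finitely many $R$-types.
\end{lemma}
\begin{proof}
Take $z = e$. For each $y$, the number $\frac12(|o| + |x| - |o-y| - |y-x|)$ is at most $(o|x)_e$, with equality if $y \in [o,x]$. If $(o|x)_e \le R+1+\delta$ then $[o,x]$ meets a ball $B(e,R')$, where $R' \ge R+1+\delta$ depends only on $R$. Otherwise take $y \in [e,o]$ with $|y| = R+1+\delta$; the number then equals $(x|y)_e \ge R+1$. Thus $\min\{(o|\cdot)_e, R+1\}$ is determined by the integers $|o-y| - |o|$ for $y \in B(e,R')$. These lie in $[-R',R']$.
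\end{proof}

A {\em cochain} will mean an alternating complex cochain on $\cR$, not necessarily homogeneous and with no growth condition. The coboundary is $d$, and $\Gamma$ acts by left translation. We write $f(x)$ for the value at $x$ of the degree-zero part of $f$, and $1$ for the constant $0$-cochain. For $X \subset \Gamma$, the phrases ``on $X$'' and ``supported in $X$'' refer to the simplices with all vertices in $X$. We write $\|f\|_X$ for the supremum norm on $X$, and $\|f\| = \|f\|_\Gamma$. A function $u$ on $\Gamma$ multiplies cochains by $\bar u$, its average over the vertices of a simplex.

A constant $\epsilon > 0$ will be fixed in Lemma \ref{flow}. We say that $f = \sum_k f^k$ {\em decays} if $df^0$, and $f^k$ for $k \ge 1$, are $O(e^{-\epsilon |x|})$ on the simplices containing $x$. In this case $f$ is bounded, and summing $df^0$ along geodesics from $z$ gives
\begin{equation} \label{osc}
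\|f - f(z)1\|_{\Sh_R(e,z)} \: \le \: C_{f,R} \: e^{-\epsilon|z|}.
\end{equation}

\begin{definition}
A $\Gamma$-invariant linear space $M$ of cochains has {\em finite type} if for each $R$ there is a finite-dimensional $V \subset M$ with the following property. For each $f \in M$ and all but finitely many $z$, the cochain $f$ agrees on $\Sh_R(e,z)$ with an element of $zV$.
\end{definition}

\subsection{The flow}

We use a variant of the construction in \cite{Mineyev}. Fix $o \in \Gamma$ and put $Z_n = \{y : |o-y| = nL\}$ for $n \ge 0$. Define a linear map $q_n$ of $\C\Gamma$ as follows. If $nL < |o-x| \le (n+1)L$ then $q_n x$ is the uniform probability measure on $\{y \in Z_n : (o|x)_y \le \delta\}$. Otherwise $q_n x = x$. Put $Q_n = q_n q_{n+1} \cdots$, which is a finite product on each $x$. Then $Q_0 x = o$, and $Q_n = Q_n Q_m$ for $m \ge n$.

\begin{lemma} \label{flow}
If $|o-x| \ge nL$ then $Q_n x$ is supported on the points $y \in Z_n$ with $(x|y)_o \ge nL - 2\delta$. There are $C, \epsilon > 0$ such that for all $o$, $x$, $x'$ and $n$,
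\begin{equation} \label{contract}
\|Q_n x - Q_n x'\|_{\ell^1} \: \le \: C \: e^{-2\epsilon((x|x')_o - nL)}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows by downward induction on $n$, since $\min\{(n+1)L - 2\delta, nL - \delta\} - \delta = nL - 2\delta$. Suppose that $(x|x')_o \ge (n+1)L$, and let $y$ and $y'$ be in the supports of $Q_{n+1}x$ and $Q_{n+1}x'$. Then $(y|y')_o \ge (n+1)L - 4\delta \ge nL$. So a point of $[o,y] \cap Z_n$ lies in the supports of both $q_n y$ and $q_n y'$. These supports have at most $a = \# B(e, L+2\delta)$ elements. Hence
\[
\|Q_n x - Q_n x'\|_{\ell^1} \: \le \: (1 - a^{-1}) \: \|Q_{n+1} x - Q_{n+1} x'\|_{\ell^1},
\]
and iterating gives (\ref{contract}).
\end{proof}

For $y \in Z_n$, let $\chi_{o,y}(x)$ be the coefficient of $y$ in $Q_n x$. This function is supported in $\Sh_{2\delta}(o,y)$, and $\sum_{y \in Z_n} \chi_{o,y}$ is the indicator function of $\{x : |o-x| \ge nL\}$. A {\em $k$-spline} is a cochain
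\[
(x_0, \ldots, x_k) \: \longmapsto \: \det \left( \chi_{o,y_i}(x_j) \right),
\]
for some $o$, $n$ and $y_0, \ldots, y_k \in Z_n$. Let $\cW$ be the span of the splines and the finitely supported cochains. It contains $1 = \chi_{o,o}$. We regard an oriented simplex $\sigma$ as an element $x_0 \wedge \ldots \wedge x_k$ of the exterior algebra of $\C\Gamma$, and extend $q_n$ and $Q_n$ multiplicatively.

Given $o$, $z$ and $R$, let $m = m(o,z,R)$ be the largest integer with $mL \le \max\{0, |o-z| - R\}$.

\begin{lemma} \label{splinelemma}
1. For each $R$ there is a space $W_R$, spanned by finitely many splines, such that for all $o$ and $z$, any cochain that is a linear function of $Q_m \sigma$ agrees on $\Sh_R(o,z)$ with an element of $zW_R$. \\
2. There are only finitely many functions of the form $y^{-1}\chi_{o,y}$. \\
3. $\cW$ has finite type and its elements decay.
\end{lemma}
\begin{proof}
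Let $x \in \Sh_R(o,z)$, so that $(x|z)_o \ge mL$. If $n \ge m$ then by Lemma \ref{flow}, each $y$ in the support of $Q_n x$ has $(y|z)_o \ge mL - 3\delta$. Hence $y \in \Sh_{R+L+3\delta}(o,z)$, and if $n = m$ then $|y-z| \le R+L+6\delta$. The rule defining $q_n$ involves $o$ only through differences of distances to $o$ and their residues modulo $L$. So, up to translation, the steps of the flow from $x$ down to $Z_m$ are determined by the $(R+L+3\delta)$-type of $(o,z)$.

A linear function of $Q_m\sigma$ is, on $\Sh_R(o,z)$, a combination of the splines with $y_i \in Z_m \cap B(z, R+L+6\delta)$. Choosing one pair $(o,e)$ of each type proves part 1. Taking $z = y$ and $R = 2\delta$ proves part 2. Finite type follows from part 1, (\ref{sh1}) and $Q_n = Q_nQ_m$. Decay follows from (\ref{contract}) and
\begin{equation} \label{wedge}
Q_n \sigma \: = \: Q_n x_0 \wedge Q_n(x_1 - x_0) \wedge \ldots \wedge Q_n(x_k - x_0). \qedhere
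\end{equation}
\end{proof}

\subsection{A contracting homotopy}

\begin{proposition} \label{homotopy}
There are operators $h_o$ of degree $-1$ on cochains, continuous for pointwise convergence, with $g h_o g^{-1} = h_{go}$, $(h_o f)(o) = 0$ and
\begin{equation} \label{dh}
(d h_o + h_o d) f \: = \: f - f(o)1.
\end{equation}
They preserve decay. For each $R$ there is an $R' \ge R$ such that the following hold for all $o$ and $z$. \\
1. If $f$ is supported in $\Sh_R(o,z)$ then $h_o f$ is supported in $\Sh_{R'}(o,z)$, and $\|h_o f\|_{B(z,r)} \le C_{R,r} \|f\|_{B(z,r+R')}$. Up to translation, the restriction of $h_o$ to such cochains is determined by the $R'$-type of $(o,z)$. \\
2. If $f$ vanishes on $\Sh_{R'}(o,z)$ then $h_o f$ agrees on $\Sh_R(o,z)$ with an element of $zW_R$.
\end{proposition}
\begin{proof}
The chain complex of $\cR$ is a subcomplex of $\bigwedge^{*+1} \C\Gamma$, and a direct summand in each degree. Both are projective resolutions of $\C$ over $\C\Gamma$. So there is a $\Gamma$-equivariant chain retraction $\kappa$ from the second onto the first. On simplices of bounded diameter, $\kappa$ has bounded $\ell^1$-norm and moves supports by a bounded distance.

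Let $b_n(x_0 \wedge \ldots \wedge x_k)$ be the antisymmetrization, in $x_0, \ldots, x_k$, of the prism
\[
\sum_{i=0}^k (-1)^i \: q_n x_0 \wedge \ldots \wedge q_n x_i \wedge x_i \wedge \ldots \wedge x_k.
\]
Then $\partial b_n + b_n \partial = 1 - q_n$. Put
\begin{equation} \label{hdef}
(h_o f)(\sigma) \: = \: \sum_{n \ge 0} f(\kappa \, b_n Q_{n+1} \sigma).
\end{equation}
Let $x$ be a vertex of $\sigma$. The chain $\kappa b_n Q_{n+1}\sigma$ vanishes when all vertices of $\sigma$ are in $B(o,nL)$. So the sum is finite, $(h_of)(o) = 0$, and (\ref{dh}) follows by telescoping. By Lemma \ref{flow}, this chain is supported within a fixed integer distance $c$ of a point $y_n \in [o,x]$ with $|o-y_n| = \min\{nL, |o-x|\}$. Its $\ell^1$-norm is bounded. If $\dim \sigma \ge 1$ then by (\ref{wedge}) the norm is $O(e^{-2\epsilon(|o-x| - nL)})$. Summing a geometric series shows that if $f$ decays then so does the part of $h_of$ of positive degree. For the part of degree zero, use $dh_o f^1 = f^1 - h_o df^1$.

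In part 1, if the $n$-th term of (\ref{hdef}) is nonzero then $y_n \in \Sh_{R+c}(o,z)$. This implies that $x \in \Sh_{R+c}(o,z)$, that $nL \ge |o-z| - R - c$ and that $|y_n - z| \le |x-z| + 2(R+c)$. The statements about support and norm follow. These terms only involve steps of the flow that start in $\Sh_{R+c+L}(o,z)$ and stay above the level $m(o,z,R+c+L)$. By the proof of Lemma \ref{splinelemma}, they are determined by the type.

In part 2, put $m = m(o,z,R)$ and take $\sigma$ in $\Sh_R(o,z)$. If $n \ge m$ then $y_n \in \Sh_{R+L+\delta}(o,z)$, so the $n$-th term vanishes when $R' \ge R+L+\delta+c$. If $n < m$ then the $n$-th term is a linear function of $Q_m \sigma$, and Lemma \ref{splinelemma} applies.
\end{proof}

\subsection{A smoothed distance}

Mineyev and Yu constructed a metric whose mixed differences decay exponentially \cite{MY}. We need a version of finite type. Put
\begin{equation}
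\rho(o,x) \: = \: \sum_{w \in \Gamma} \psi_w(o,x), \qquad \psi_w(o,x) \: = \: \sum_{y,y'} \chi_{w,y}(o) \: \chi_{w,y'}(x),
\end{equation}
where the last sum is over the pairs with $|w-y| = |w-y'| = L$ and $(y|y')_w \le 2\delta$. Then $0 \le \psi_w \le 1$. As $L > 6\delta$, Lemma \ref{flow} and hyperbolicity show that $\psi_w(o,x) = 0$ unless $(o|x)_w \le 4\delta$ and $w$ is at distance at least $L$ from both $o$ and $x$. If moreover $w \in [o,x]$ then $\psi_w(o,x) = 1$. So $\rho$ is finite, nonnegative, symmetric and $\Gamma$-invariant, with
\begin{equation} \label{rholower}
\rho(o,o) \: = \: 0, \qquad \rho(o,x) \: \ge \: |o-x| - 2L.
\end{equation}
Write $\rho_o = \rho(o, \cdot)$. Let $\cU$ be the span of the $0$-splines and the functions $\rho_o - \rho_{o'}$.

\begin{proposition} \label{rho}
The space $\cU$ has finite type and its elements decay. For each $R$ there are a finite-dimensional $U \subset \cU$ and a constant $C$ such that for all $o$ and $z$,
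\begin{equation} \label{additive}
\rho_o \: = \: \rho(o,z) + \rho_z + u \quad \text{on } \Sh_R(o,z), \qquad u \in zU, \quad \|u\| \le C.
\end{equation}
In particular, $\rho$ is Lipschitz in each variable, say with constant $\ell$.
\end{proposition}
\begin{proof}
Suppose that $|o-o'| \le 1$ and $|x-x'| \le 1$. By (\ref{contract}), the mixed difference of $\psi_w$ at these points is $O(e^{-2\epsilon(|o-w| + |w-x|)})$. It vanishes except for $O(1+|o-x|)$ points $w$. Hence
\[
|\rho(o,x) - \rho(o',x) - \rho(o,x') + \rho(o',x')| \: \le \: C e^{-\epsilon|o-x|}.
\]
This shows that $\rho_o - \rho_{o'}$ decays. If $(o|x)_z \le R$ then the $i$-th point of a geodesic from $z$ to $o$ is at distance at least $i+j-2R$ from the $j$-th point of a geodesic from $z$ to $x$. Summing mixed differences over $i$ and $j$ bounds $\rho(o,x) - \rho(o,z) - \rho(z,x)$ in terms of $R$.

Now take $z = e$, and let $s_w$ be the indicator function of $\Sh_{R+\delta}(w,e)$. If $(o|x)_e \le R$ then for each $w$, either $s_w(x) = 1$ or $s_w(o) = 1$. For such pairs,
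\[
\rho(o,x) \: = \: \sum_w s_w(x) \: \psi_w(o,x) \: + \: \sum_w (1 - s_w(x)) \: s_w(o) \: \psi_w(o,x).
\]
By Lemmas \ref{types} and \ref{splinelemma}.1, the functions $s_w \chi_{w,y}$ with $w \in \Gamma$ and $|w-y| = L$ span a finite-dimensional space. The first sum belongs to this space as a function of $x$, and the second as a function of $o$. So both sums are kernels of finite rank.

Consequently, as $(o,e)$ runs through a given $R$-type, the restrictions of $\rho_o - \rho(o,e) - \rho_e \in \cU$ to the common shadow form a bounded subset of a finite-dimensional space. Lifting that space linearly to $\cU$ proves (\ref{additive}). Finite type follows from (\ref{additive}), (\ref{sh1}) and Lemma \ref{splinelemma}.
\end{proof}

\section{Smooth cochains} \label{smooth}

In this section we construct a complex that is contractible and also admits multiplication by the functions $\rho_o - \rho_{o'}$. Closing up under both operations is an infinite process. We show that to any given order, it stops after finitely many steps. The mechanism, that each further factor gains a fixed amount of regularity, is familiar from iterated integrals and regularity structures \cite{Hairer}.

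\begin{definition}
The space $\cA$ of {\em smooth cochains} is the smallest linear space that contains $\cW$ and is stable under $d$, under all $h_o$, and under multiplication by $\bar u$ for all $u \in \cU$.
\end{definition}

It is graded and $\Gamma$-invariant, and its elements decay. Let $\cA_0$ be the closure of $\cW$ under $d$ and the $h_o$. Let $\cA_{j+1}$ be the closure, under these operators, of the span of $\bar{\cU} \cA_j$. Then $\cA$ is the increasing union of the $\cA_j$. Each of these closures is reached by finitely many steps of the form
\begin{equation} \label{step}
M \: \longmapsto \: M + dM + \sum_o h_o M,
\end{equation}
because of (\ref{dh}), the relation $d^2 = 0$ and the fact that $h_o$ lowers degree.

Let $V$ be a finite-dimensional space of cochains and let $0 < \alpha \le \infty$. Write $f \in \cT^\alpha_R(V)$ if for all but finitely many $z$ there is a $P_z \in zV$, such that for every $r$,
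\begin{equation} \label{expansion}
\|f - P_z\|_{\Sh_R(e,z) \cap B(z,r)} \: \le \: C_{f,r} \: e^{-\alpha|z|}.
\end{equation}
For $\alpha = \infty$ this means that $f = P_z$ on $\Sh_R(e,z)$.

\begin{lemma} \label{germ}
For each $R$ there is an $R^*$ with the following property. For each finite-dimensional $V$ there is a finite-dimensional $V' \subset \cW + dV + \sum_o h_o V$ such that $d$ and all of the $h_o$ map $\cT^\alpha_{R^*}(V)$ into $\cT^\alpha_R(V')$, for all $\alpha$.
\end{lemma}
\begin{proof}
The statement for $d$ is clear. In the notation of Proposition \ref{homotopy}, put $R_1 = (R+\delta)'$ and $R^* = R_1 + \delta$. Let $(o_1,e), \ldots, (o_n,e)$ represent the $R_1'$-types, and put $V' = W_{R+\delta} + dV + \sum_i h_{o_i}V$.

Fix $o$ and $f \in \cT^\alpha_{R^*}(V)$. By (\ref{sh1}), for all but finitely many $z$,
\[
\Sh_R(e,z) \subset X := \Sh_{R+\delta}(o,z), \qquad X_1 := \Sh_{R_1}(o,z) \subset \Sh_{R^*}(e,z).
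\]
Choose $i$ so that $(o,z)$ and $(zo_i,z)$ have the same $R_1'$-type. Let $1_{X_1}$ denote the cutoff to the simplices in $X_1$. By Proposition \ref{homotopy}, on $X$ and modulo $zW_{R+\delta}$,
\begin{align*}
h_o f \: = \: h_o (1_{X_1} f) \: & = \: h_{zo_i}(1_{X_1} P_z) + h_o (1_{X_1}(f - P_z)) \\
& = \: h_{zo_i} P_z + h_o (1_{X_1}(f - P_z)).
\end{align*}
The first term is in $zV'$. The second is $O(e^{-\alpha|z|})$ on each ball $B(z,r)$.
\end{proof}

\begin{proposition} \label{taylor}
Each $\cA_j$ has finite type. For all $N < \infty$ and $R$, there is a finite-dimensional $V \subset \cA$ such that $\cA \subset \cT^N_R(V)$.
\end{proposition}
\begin{proof}
If $M \supset \cW$ has finite type then so does the span of $\bar{\cU} M$, by Proposition \ref{rho}, and so does the right-hand side of (\ref{step}), by Lemma \ref{germ}. This proves the first statement.

Let $\cT$ be the space of those $f \in \cA$ such that for all $j \ge 0$ and all $R$, we have $f \in \cT^{(j+1)\epsilon}_R(V)$ for some finite-dimensional $V \subset \cA_j$, which may depend on $f$. It contains $\cW$. By Lemma \ref{germ}, it is stable under $d$ and the $h_o$. Given $f \in \cT$ and $R$, let $P^j_z$ be the approximations of order $(j+1)\epsilon$, and put $P^{-1}_z = 0$. Given $u \in \cU$, for large $|z|$ we have $u = u_z \in zU$ on $\Sh_R(e,z)$, where $U \subset \cU$ is finite-dimensional. On this shadow,
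\[
\bar u f - u(z) P^j_z - (\bar u_z - u(z)) P^{j-1}_z \: = \: u(z) (f - P^j_z) + (\bar u - u(z)) (f - P^{j-1}_z).
\]
By (\ref{osc}), the right-hand side is $O(e^{-(j+1)\epsilon|z|})$ on each ball $B(z,r)$. The terms subtracted on the left lie in the $z$-translate of a fixed finite-dimensional subspace of $\cA_j$. Thus $\bar u f \in \cT$, and so $\cT = \cA$.

It remains to make $V$ independent of $f$. Choose $j$ with $(j+1)\epsilon \ge N$, and let $V$ be the space given by the finite type of $\cA_j$ for the parameter $R$. Any $f \in \cA$ lies in $\cT^N_\delta(V_f)$ for some finite-dimensional $V_f \subset \cA_j$. Fix $n \ge R$ so large that whenever $|z-z'| = n$, each element of $z'V_f$ agrees on $\Sh_R(z',z)$ with an element of $zV$. Given $z$ with $|z|$ large, take $z' \in [e,z]$ at distance $n$ from $z$. By (\ref{sh2}), the approximation $P_{z'} \in z'V_f$ gives an element of $zV$ that satisfies (\ref{expansion}) with $\alpha = N$.
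\end{proof}

\begin{lemma} \label{localize}
Given $R$ and a finite-dimensional $E \subset \cA$, there are a finite-dimensional $E' \subset \cA$ and a constant $C$ such that for all $w, y \in \Gamma$ and $a \in wE$,
\[
a \: = \: a(y)1 + a' \ \text{ on } \Sh_R(w,y), \qquad a' \in yE', \quad \|a'\| \le C e^{-\epsilon|w-y|} \|a\|.
\]
The same holds with $\cU$ in place of $\cA$.
\end{lemma}
\begin{proof}
Take $w = e$. Finite type gives a space $E'$ that contains suitable $y^{-1}a'$, apart from the norm bound, once we add to it $1$ and finitely many translates of $E$. There are finitely many sets $y^{-1}\Sh_R(e,y)$. For each of them, choose a linear section of the restriction map of $E'$ to that set, and apply (\ref{osc}).
\end{proof}

\section{A family of Sobolev complexes} \label{sobolev}

In this section we complete the cochain complex, using the local distance to the Taylor polynomials. The completions depend on a parameter $t \in [0,T]$. At $t = T$ we get square-summable cochains, while at $t = 0$ the differential commutes with $\Gamma$.

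\subsection{The norms}

Put
\[
T = v+1, \qquad N = v + 1 + (T+1)\ell, \qquad R_0 = L + 2\delta.
\]
By Proposition \ref{taylor} there is a finite-dimensional graded $V \subset \cA$, containing $1$, with $\cA \subset \cT^N_{R_0+\delta}(V)$. Given $o$, put $Z(o) = \bigcup_n Z_n$. For $z \in Z(o)$, put
\[
X_z = \Sh_{R_0}(o,z), \qquad Y_z = X_z \cap B(z,r_0).
\]
Here $r_0 \ge 2L + 2R_0$ is chosen so that whenever $|z-z'| \le L + 2R_0 + 2\delta$, an element of $zV + z'V$ that vanishes on $Y_z \cap Y_{z'}$ also vanishes on $X_z \cap X_{z'}$. This is possible because $V$ is finite-dimensional and there are finitely many configurations $(z,z',X_z,X_{z'})$ up to translation.

For $z \neq o$, let $\cK_{o,z}$ be the space of cochains on $Y_z$, with the $\ell^2$ inner product. Given a cochain $f$, choose $P_z \in zV$ whose restriction to $Y_z$ is closest to that of $f$. For $z = o$, let $\cK_{o,o}$ consist of the cochains on $Y_o$ that vanish at the vertex $o$, and put $P_o = f(o)1$. In both cases, define
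\[
D_{o,z} f \: = \: (f - P_z) \big|_{Y_z} \: \in \: \cK_{o,z}.
\]
This is linear in $f$, preserves degree and annihilates $1$. Its norm is at most $C \|f\|_{B(z,r_0)}$. For $0 < t \le T$, put
\begin{equation} \label{norm}
\|f\|_{o,t}^2 \: = \: t \: |f(o)|^2 \: + \: \sum_{z \in Z(o)} e^{-2t\rho(o,z)} \: \|D_{o,z}f\|^2.
\end{equation}
Then $\|gf\|_{go,t} = \|f\|_{o,t}$.

\begin{lemma} \label{synthesis}
There are a finite-dimensional $E_0 \subset \cA$ and uniformly bounded degree-preserving linear maps $S_{o,z} : \cK_{o,z} \rightarrow zE_0$, whose values are supported in $X_z$ and vanish at $o$, such that every cochain satisfies
\begin{equation} \label{reconstruct}
f \: = \: f(o)1 \: + \: \sum_{z \in Z(o)} S_{o,z} D_{o,z} f.
\end{equation}
The sum is finite on each simplex.
\end{lemma}
\begin{proof}
Write $\chi_z = \chi_{o,z}$, so that $\bar\chi_z$ is supported in $X_z$. Put $\theta_n = \sum_{z \in Z_n} \bar\chi_z$ and $f_n = f + \sum_{z \in Z_n} \bar\chi_z (P_z - f)$. Then $f_0 = f(o)1$, and on a given simplex $f_n = f$ for large $n$. If $z' \in Z_{n+1}$ then $\theta_n \bar\chi_{z'} = \bar\chi_{z'}$. Hence
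\[
f_{n+1} - f_n \: = \sum_{z \in Z_n, \: z' \in Z_{n+1}} \bar\chi_z \bar\chi_{z'} (P_{z'} - P_z) \: + \: \sum_{z \in Z_n} (1 - \theta_{n+1}) \bar\chi_z (f - P_z).
\]
The multiplier $(1-\theta_{n+1})\bar\chi_z$ is supported in $Y_z$, so in the second sum we can replace $f - P_z$ by $D_{o,z}f$. In the first sum, a term vanishes unless $|z-z'| \le L+2R_0+2\delta$. The restriction of $P_{z'} - P_z$ to $Y_z \cap Y_{z'}$ is that of $D_{o,z}f - D_{o,z'}f$. For each configuration, choose a degree-preserving linear map $J$ from the cochains on $Y_z \cap Y_{z'}$ to $zV + z'V$ that is right inverse to restriction, on the image of the latter. By the choice of $r_0$, the term equals
\[
\bar\chi_z \bar\chi_{z'} J D_{o,z} f \: - \: \bar\chi_z \bar\chi_{z'} J D_{o,z'} f.
\]
Define $S_{o,z}$ by collecting the operators that are applied to $D_{o,z}f$. By Lemma \ref{splinelemma}.2, only finitely many maps arise up to translation. Their values vanish at $o$ since $\chi_z(o) = 0$ for $z \neq o$.
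\end{proof}

The Taylor theorem enters through the following estimate.

\begin{lemma} \label{molecule}
Given $R$, a number $c$ and finite-dimensional spaces $E \subset \cA$ and $U \subset \cU$, there is a constant $C$ with the following property. Suppose that $z \in Z(o)$, $(o|z)_y \le R$, $a \in yE$, $u \in yU$ and $\|u\| \le c$. Put $b = (e^{\bar u} - 1)a$. Then
\[
\|D_{o,z} a\| \le C e^{-N|y-z|} \|a\|, \qquad \|D_{o,z} b\| + \|D_{o,z} db\| \le C e^{-N|y-z|} \|u\| \|a\|.
\]
\end{lemma}
\begin{proof}
This is clear when $|y-z|$ is bounded. If $|y-z| > R + R_0 + \delta$ then $z \neq o$ and $(o|y)_z > R_0 + \delta$, so $X_z \subset \Sh_{R_0+\delta}(y,z)$. The first estimate follows from the choice of $V$, applied to a basis of $E$.

Choose an integer $n \ge N/\epsilon$. On $B(z,r_0)$ we have $\bar u - u(z) = O(e^{-\epsilon|y-z|})$. Since $b = \int_0^1 e^{s\bar u} \bar u a \, ds$, on this ball
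\[
b \: = \: \int_0^1 e^{su(z)} \sum_{i < n} \frac{s^i}{i!} (\bar u - u(z))^i \: \bar u a \: ds \: + \: O\left( e^{-N|y-z|} \|u\| \|a\| \right).
\]
The integral lies in the $y$-translate of a fixed finite-dimensional subspace of $\cA$, and has norm $O(\|u\| \|a\|)$. The same is true of its coboundary. Now apply the first estimate.
\end{proof}

If a cochain is supported in $\Sh_R(o,y)$ then $D_{o,z}$ annihilates it unless $(o|z)_y \le R + r_0$. So when $a$ has such a support, the estimates of Lemma \ref{molecule} hold for all $z \in Z(o)$.

\subsection{The operators}

We now take $o = e$. Let $\cH_t$ be the space of cochains with $\|f\|_{e,t} < \infty$. Define a representation of $\Gamma$ on cochains by
\begin{equation}
\pi_t(g) f \: = \: e^{t\bar\rho_e} \: g \: (e^{-t\bar\rho_e} f) \: = \: e^{t(\bar\rho_e - \bar\rho_g)} \: gf.
\end{equation}
Let $\cK$ be the Hilbert direct sum of the spaces $\cK_{e,z}$. Put
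\[
D_t f \: = \: \left( e^{-t\rho(e,z)} D_{e,z} f \right)_z, \qquad S_t c \: = \: \sum_w e^{t\rho(e,w)} S_{e,w} c_w.
\]
Then $S_t D_t f = f - f(e)1$. So $p_t = D_t S_t$ is idempotent. We will see that it is bounded, so that $f \mapsto (\sqrt{t} f(e), D_t f)$ identifies $\cH_t$ isometrically with the Hilbert space $\C \oplus p_t \cK$. We define $\cH_0 = \C \oplus p_0 \cK$.

\begin{proposition} \label{operators}
1. The matrices of $p_t$, $D_t d S_t$ and $D_t h_e S_t$ have entries $O(e^{-(v+1)|z-w|})$. For fixed $g$, the matrix of $D_t \pi_t(g) S_t$ has entries $O(e^{-(v+1)|z-gw|})$. These operators are bounded on $\cK$ and norm-continuous in $t \in [0,T]$. \\
2. The commutator $[d, \pi_t(g)]$ is compact on $\cH_t$. \\
3. On $\C \oplus p_t\cK$, the operators $d$, $h_e$ and $\pi_t(g)$ extend norm-continuously to $t = 0$. There $\pi_0 = 1 \oplus \pi'$, where $\pi'$ commutes with $d$, and $d$ is exact on $p_0\cK$. \\
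4. The norm $\|f\|_{e,T}$ is equivalent to the $\ell^2$-norm of $e^{-T\bar\rho_e} f$.
\end{proposition}
\begin{proof}
Allow complex $t$ with $|t| \le T+1$. Let $c \in \cK_{e,w}$ be a unit vector. By Proposition \ref{homotopy}.1, the cochains $S_{e,w}c$, $dS_{e,w}c$ and $h_eS_{e,w}c$ are uniformly bounded, lie in the $w$-translate of a fixed finite-dimensional subspace of $\cA$, and are supported in $\Sh_R(e,w)$ for a fixed $R$. Lemma \ref{molecule} gives a factor $e^{-N|z-w|}$, while the weights cost at most $e^{(T+1)\ell|z-w|}$. This proves the first three bounds.

Now fix $g$, and put $\beta = \rho_e - \rho_g$ and $a = gS_{e,w}c$. Both $a$ and $da$ are supported in $\Sh_{R_0+L+|g|}(e,gw)$. By Lemma \ref{localize}, on this set $\beta = \beta(gw) + u$ with $u \in gwU$ and $\|u\| = O(e^{-\epsilon|w|})$, where $U \subset \cU$ is finite-dimensional. Then
\begin{align*}
\pi_t(g) S_{e,w} c \: & = \: e^{t\beta(gw)} \left( a + (e^{t\bar u} - 1) a \right), \\
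[d, \pi_t(g)] S_{e,w} c \: & = \: e^{t\beta(gw)} \left( d((e^{t\bar u} - 1) a) - (e^{t\bar u} - 1) da \right).
\end{align*}
Since $|\rho(e,w) - \rho(e,z)| \le \ell(|g| + |z-gw|)$, Lemma \ref{molecule} gives the remaining bound in part 1. For the commutator it gives the same bound with an extra factor $e^{-\epsilon|w|}$. The Schur test now proves boundedness, and compactness of the commutator on $p_t\cK$. The entries are holomorphic in $t$ and the bounds are uniform, so the operators are holomorphic in norm.

The other entries of $\pi_t(g)$ on $\C \oplus p_t\cK$ are the scalar $e^{-t\rho(e,g)}$, the functional $c \mapsto \sqrt{t} \, e^{-t\rho(e,g)} (S_t c)(g^{-1})$ and the vector $t^{-1/2} D_t(e^{t\beta} - 1)$. By Lemma \ref{molecule}, $D_t(e^{t\beta} - 1) \in \cK$ is holomorphic in $t$ and vanishes at $0$. So the off-diagonal entries are continuous and $O(\sqrt{t})$. This completes part 2. In the limit, $\pi'$ is the translation action on cochains modulo constants. The operators $d$ and $h_e$ vanish on $\C$ and preserve $p_t\cK$, where $dh_e + h_ed = 1$. This proves part 3.

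In part 4, one inequality holds because $D_{e,z}$ is local and $\rho$ is Lipschitz. For the other, (\ref{rholower}) and (\ref{additive}) show that the entry of $e^{-T\bar\rho_e}S_T$ between $w$ and a simplex containing $x$ is $O(e^{-T|w-x|})$. As $T > v$, the Schur test applies. Also, $e^{-T\rho_e}$ is square-summable.
\end{proof}

\subsection{Uniform boundedness}

So far the bounds on $\pi_t(g)$ depend on $g$. To remove this dependence, we show that a change of basepoint is almost diagonal, except along the geodesic between the two basepoints. There it is dominated by a convolution with a summable sequence.

\begin{proposition} \label{ub}
$\sup \{ \|\pi_t(g)\| : g \in \Gamma, \ 0 \le t \le T \} < \infty$.
\end{proposition}
\begin{proof}
By continuity and equivariance, it suffices to show that
\begin{equation} \label{change}
\| e^{t(\bar\rho_{o'} - \bar\rho_o)} f \|_{o',t} \: \le \: C \: \|f\|_{o,t}
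\end{equation}
for $0 < t \le T$. In this proof no constant depends on $o$, $o'$ or $t$. By Lemma \ref{synthesis},
\[
f \: = \: f(o)1 + \sum_{w \in Z(o)} e^{t\rho(o,w)} a_w, \qquad \sum_w \|a_w\|^2 \le C \|f\|^2_{o,t},
\]
where $a_w \in wE_0$ is supported in $\Sh_{R_0}(o,w)$. By (\ref{additive}), the image of the $w$-th term is
\[
b_w \: = \: e^{t(\bar\rho_{o'} - \bar\rho_w - \bar u_w)} \: a_w,
\]
where $u_w$ is bounded and lies in the $w$-translate of a fixed finite-dimensional subspace of $\cU$.

Given $z \in Z(o')$, choose $y \in [w,o']$ with $|w-y| = \lfloor (o'|z)_w \rfloor$. Hyperbolicity gives $(w|z)_y \le \delta$ and $(o'|z)_y \le \delta+1$. So $B(z,r_0)$ lies in both $\Sh_R(w,y)$ and $\Sh_R(o',y)$, with $R = r_0 + \delta + 1$. Apply (\ref{additive}) at $y$ to $\rho_{o'}$ and $\rho_w$, and apply Lemma \ref{localize} to $u_w$ and $a_w$. On $B(z,r_0)$ we obtain
\[
b_w \: = \: e^{t(\rho(o',y) - \rho(w,y))} \: e^{t\bar u} \left( a_w(y)1 + a' \right).
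\]
Here $u$ and $a'$ lie in the $y$-translates of fixed finite-dimensional subspaces of $\cU$ and $\cA$, with $\|u\| \le C$ and $\|a'\| \le C e^{-\epsilon|w-y|} \|a_w\|$. Write $e^{t\bar u} = 1 + (e^{t\bar u} - 1)$ and recall that $D_{o',z}1 = 0$. We have $\rho(o',z) \ge \rho(o',y) - C$ by (\ref{additive}). Lemma \ref{molecule} and (\ref{rholower}) now give
\begin{equation} \label{key}
e^{-t\rho(o',z)} \|D_{o',z} b_w\| \: \le \: C \: k_t(|w-y|) \: e^{-N|y-z|} \: \|a_w\|, \qquad k_t(n) = e^{-\epsilon n} + t e^{-tn}.
\end{equation}

Put $R_1 = R_0 + r_0 + \delta$ and $I = \{x : (o|o')_x \le R_1\}$. If $D_{o',z}b_w \neq 0$ then $(o|z)_w \le R_0 + r_0$. By hyperbolicity, either $(o'|z)_w \le R_1$ or $(o|o')_w \le R_1$. In the first case $|w-y| \le R_1$. In the second case $w \in I$, and also $y \in I$ because $y \in [w,o']$. So the left-hand side of (\ref{key}) is at most $C\|a_w\|$ times
\[
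e^{-N|w-z|} \: + \: 1_I(w) \sum_{y \in I} k_t(|w-y|) \: e^{-N|y-z|}.
\]
The kernel $e^{-N|y-z|}$ is bounded on $\ell^2(\Gamma)$. The kernel $k_t(|w-y|)$ on $I \times I$ has row and column sums at most $C\sum_n k_t(n)$, which is bounded for $0 < t \le T$. This controls the contribution of $\sum_w b_w$ to the second term of (\ref{norm}).

For the first term, $b_w(o') = 0$ unless $w \in I$, and $|b_w(o')| \le C e^{-t|w-o'|} \|a_w\|$. By the Cauchy-Schwarz inequality,
\[
t \: \Big| \sum_w b_w(o') \Big|^2 \: \le \: C \: t \sum_{n \ge 0} e^{-2tn} \sum_w \|a_w\|^2 \: \le \: C \sum_w \|a_w\|^2.
\]

It remains to treat the constant, whose image is $f(o)b$ with $b = e^{t(\rho_{o'} - \rho_o)}$. The proof of (\ref{key}) applies with $w = o$, $a_w = 1$ and $a' = 0$. It gives the bound $C t e^{-t|o-y|} e^{-N|y-z|}$, with $y \in I$. The sum of the squares over $z$ is at most $Ct^2 \sum_n e^{-2tn} \le Ct$. As $|b(o')| \le 1$, we get $\|b\|^2_{o',t} \le Ct$. This proves (\ref{change}).
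\end{proof}

\section{A homotopy of K-cycles} \label{cycles}

In this section we make the Sobolev complexes into a homotopy of K-cycles. Since $\pi_t$ is not unitary, the adjoint of $d$ need not commute with it modulo compact operators. We replace the adjoint by an average of the contracting homotopies, using the amenability of the action on the limit set.

We write $\equiv$ for equality modulo compact operators or, in a multiplier algebra $M(J)$, modulo $J$. We will twice use the following consequence of the existence of quasicentral approximate units \cite{Arveson}.

\begin{lemma} \label{qc}
Let $J$ be a separable $C^*$-algebra, let ${\mathcal X} \subset M(J)$ be countable and let ${\mathcal F}_1, {\mathcal F}_2, \ldots \subset J$ be finite. There are positive $\eta_0, \eta_1, \ldots \in J$ such that $\sum \eta_n^2 = 1$ strictly, $\sum \|[\eta_n, X]\| < \infty$ for $X \in {\mathcal X}$, and $\|\eta_n k\| \le 2^{-n}$ for $k \in {\mathcal F}_n$.
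\end{lemma}

For a bounded sequence $y_n \in M(J)$, the sum $y = \sum \eta_n y_n \eta_n$ then converges strictly. If $X \in {\mathcal X}$ then $Xy \equiv \sum \eta_n X y_n \eta_n$ and $yX \equiv \sum \eta_n y_n X \eta_n$.

\begin{definition}
A {\em uniformly bounded cycle} is a triple $(H,\pi,F)$, where $H = H^+ \oplus H^-$ is a separable Hilbert space, $\pi$ is a representation of $\Gamma$ by even operators with $\sup_g \|\pi(g)\| < \infty$, and $F : H^+ \rightarrow H^-$ is invertible modulo compact operators, with $F\pi(g) \equiv \pi(g)F$.
\end{definition}

The definition also makes sense for adjointable operators on a countably generated Hilbert module over the continuous functions on an interval. {\em Homotopy} is the equivalence relation generated by unitary isomorphism and by the pairs of endpoints of such objects. We write $1$ for the cycle with $H^+ = \C$, $H^- = 0$ and trivial action. Conjugation by an even invertible operator does not change the homotopy class, by polar decomposition. If $F$ is an invertible exact intertwiner then the cycle is homotopic to zero, via $C_0((0,1],H)$.

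Suppose that $H$ is graded by finitely many degrees, which $\pi$ preserves, and that $d$ has degree one, with $d^2 = 0$ and $[d,\pi(g)] \equiv 0$. A {\em parametrix} is an operator $h$ of degree $-1$ such that
\begin{equation} \label{parametrix}
dh + hd \: \equiv \: 1, \qquad [h, \pi(g)] \: \equiv \: 0 \quad \text{for all } g \in \Gamma.
\end{equation}
Then $(d+h)^2 \equiv 1 + h^2$ with $h^2$ nilpotent, so $d+h$ defines a uniformly bounded cycle. The parametrices form a convex set, so the homotopy class does not depend on $h$.

Let $\cE$ be the Hilbert $C[0,T]$-module of continuous sections of $\C \oplus p_t\cK$. By Propositions \ref{operators} and \ref{ub}, it carries adjointable operators $d$ and $h_e$ and a uniformly bounded representation $\pi$, with $[d,\pi(g)] \equiv 0$ and $dh_e + h_ed \equiv 1$.

\begin{lemma} \label{average}
The complex $(\cE, \pi, d)$ has a parametrix.
\end{lemma}
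\begin{proof}
Let $\varphi \in C(\Gamma \cup \Lambda)$ act on $\cK_{e,z}$ by the scalar $\varphi(z)$. Its oscillation on balls of fixed radius tends to zero at infinity. Hence an operator $X$ with entries $O(e^{-(v+1)|z-gw|})$ satisfies $X\varphi \equiv (g\varphi) X$. In particular, $\varphi$ commutes modulo compact operators with $p$ and $p^*$, and so with the orthogonal projection onto the image of $p$. Compression therefore defines a unital $*$-homomorphism $\tau$ from $C(\Lambda)$ to the quotient ${\mathcal Q}$ of the adjointable operators on $\cE$ by the compact ones. By Proposition \ref{operators}.1, it commutes with $d$ and $h_e$, and $\pi(g)\tau(\varphi)\pi(g)^{-1} = \tau(g\varphi)$.

The elements $k_y = \pi(y) h_e \pi(y)^{-1}$ of ${\mathcal Q}$ are uniformly bounded. They commute with $\tau$ and satisfy $dk_y + k_yd = 1$. The action of $\Gamma$ on $\Lambda$ is amenable \cite{Adams}, \cite[Section 5.3]{BO}. That is, there are finite partitions of unity $\{\mu_n^y\}_{y \in \Gamma}$ in $C(\Lambda)$ such that for each $g$, the function $\sum_y |g\mu_n^y - \mu_n^{gy}|$ tends uniformly to zero as $n \rightarrow \infty$. Put $h^{(n)} = \sum_y \tau(\mu_n^y) k_y$. Factoring into a row, a diagonal matrix and a column shows that
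\[
\Big\| \sum_y \tau(\varphi_y) k_y \Big\| \: \le \: \Big\| \sum_y |\varphi_y| \Big\|_\infty \: \sup_y \|k_y\|.
\]
Hence the $h^{(n)}$ are bounded, $dh^{(n)} + h^{(n)}d = 1$ and $\|[h^{(n)}, \pi(g)]\| \rightarrow 0$ in ${\mathcal Q}$.

Take a bounded sequence of lifts, again denoted $h^{(n)}$, and enumerate $\Gamma$ as $g_1, g_2, \ldots$. After passing to a subsequence, for $i \le n$ the operator $[h^{(n)}, \pi(g_i)]$ is within $2^{-n}$ of a compact operator. Let ${\mathcal F}_n$ consist of these compact operators and $dh^{(n)} + h^{(n)}d - 1$. Apply Lemma \ref{qc} with ${\mathcal X} = \{d\} \cup \pi(\Gamma)$. Then $\sum \eta_n h^{(n)} \eta_n$ satisfies (\ref{parametrix}), and so does its component of degree $-1$.
\end{proof}

Let $H_1$ be the space of square-summable cochains, with the unitary action $\lambda$ of $\Gamma$ by translation. Continuous functions on the compactification $\overline{\cR} = \cR \cup \Lambda$ act on $H_1$ by evaluation at barycenters. Put
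\begin{equation} \label{witten}
d_T \: = \: e^{-T\bar\rho_e} \: d \: e^{T\bar\rho_e}, \qquad F_1 \: = \: \sign(d_T + d_T^*).
\end{equation}

\begin{proposition} \label{path}
The triple $(H_1, \lambda, F_1)$ is a cycle for $\KK^\Gamma_0(C(\overline{\cR}); \C)$. As a uniformly bounded cycle, it is homotopic to $1$.
\end{proposition}
\begin{proof}
We identify the two ends of the homotopy given by Lemma \ref{average}. By Proposition \ref{operators}.4, the complex at $t = T$ is similar to $(H_1, \lambda, d_T)$. As this has a parametrix, $\triangle = d_Td_T^* + d_T^*d_T$ is Fredholm. We invert it on the complement of its kernel. Since $\lambda$ is unitary, $d_T^*\triangle^{-1}$ is a parametrix. The operators $d_T\triangle^{-s} + d_T^*\triangle^{s-1}$, for $0 \le s \le \frac12$, join the corresponding cycle to $F_1$. The operator $d_T$ is bounded and only connects a simplex to its faces. Hence it commutes with $C(\overline{\cR})$ modulo compact operators, and so does $F_1$.

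At $t = 0$, write $\cH_0 = \C \oplus H' \oplus H''$, where $H'$ is the kernel of $d$ in $p_0\cK$ and $H''$ is its orthogonal complement there. By Proposition \ref{operators}.3, $H'$ is $\pi_0$-invariant and $d$ maps $H''$ isomorphically onto $H'$. Let $c_s$ be multiplication by $s$ on $H'$ and by $1$ on $\C \oplus H''$. Then $c_s d c_s^{-1} = sd$. If $h$ is the parametrix at $t = 0$ then
\[
\pi^s \: = \: c_s \pi_0 c_s^{-1}, \qquad h^s \: = \: s \: c_s h c_s^{-1}
\]
are polynomials in $s$. For $0 < s \le 1$, the representation $\pi^s$ commutes with $d$, and $h^s$ is a parametrix for it. By norm continuity the same holds at $s = 0$. As $\pi^s$ is obtained by multiplying an off-diagonal block of $\pi_0$ by $s$, it is bounded uniformly in $s$.

At $s = 0$ the subspace $H''$ is invariant too. We can then replace the parametrix by the inverse of $d : H'' \rightarrow H'$. The resulting cycle is the sum of $1$ and a cycle whose operator is an invertible exact intertwiner.
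\end{proof}

\section{Completely bounded homomorphisms} \label{cb}

In this section we show that uniformly bounded cycles act on the KK-groups of reduced cross-products, when the second argument is nuclear. Here $\Gamma$ can be any countable group. A {\em homomorphism} of $C^*$-algebras is linear and multiplicative, but need not preserve adjoints.

Let $B$ be a separable nuclear $C^*$-algebra, let $J$ be its stabilization and put $Q = M(J)/J$. We use two known results. First, a unital completely bounded homomorphism from a $C^*$-algebra to the operators on a Hilbert space is similar to a $*$-homomorphism \cite{Haagerup}. Second, $J^{**}$ is injective and semidiscrete; in particular, each completely positive map into $J^{**}$ is in the pointwise weak-$*$ closure of the completely positive maps into $J$ \cite[Sections 2.3 and 9.3]{BO}.

\begin{lemma} \label{unitarize}
Let $A$ be a separable $C^*$-algebra with unitization $A^+$, and let $\theta : A \rightarrow M(J)$ be a completely bounded homomorphism. There is a completely positive map $\psi : A^+ \rightarrow M(J)$ with $\psi(1) \ge 1$ and $\psi(a) \equiv \psi(1)\theta(a)$ for all $a \in A$.
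\end{lemma}
\begin{proof}
Extend $\theta$ unitally and represent $J^{**}$ faithfully on a Hilbert space. By the similarity theorem, there is an operator $s_\infty \ge 1$ such that $a \mapsto s_\infty\theta(a)$ is completely positive. Applying a conditional expectation onto $J^{**}$, we may assume that $s_\infty \in J^{**}$.

Consider the convex set of pairs $(\psi,s)$, where $\psi : A^+ \rightarrow J$ is completely positive and $s \in M(J)$ satisfies $1 \le s \le \|s_\infty\|$. By the second result above and Kaplansky's density theorem, zero is in the pointwise weak-$*$ closure of the maps $\psi - s\theta$.

Let $a_0 = 1, a_1, \ldots$ be dense in $A^+$, and apply Lemma \ref{qc} with ${\mathcal X} = \{\theta(a_i)\}$. For each $n$, the tuples $(\eta_n(\psi(a_i) - s\theta(a_i))\eta_n)_{i \le n}$ form a convex subset of $J^{n+1}$ with zero in its weak closure. By the Hahn-Banach theorem, there is a pair $(\psi_n,s_n)$ for which all entries have norm at most $2^{-n}$. Put
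\[
s \: = \: \sum_n \eta_n s_n \eta_n \: \ge \: 1, \qquad \psi(a) \: = \: \sum_n \eta_n \psi_n(a) \eta_n.
\]
The second sum converges strictly for $a = 1$, and hence for all $a$ by positivity. We have $\psi(a_i) \equiv \sum \eta_n s_n \theta(a_i) \eta_n \equiv s\theta(a_i)$. So $\psi(1) \equiv s$ and $\psi(a) \equiv \psi(1)\theta(a)$ for all $a$. Finally, add to $\psi$ a state times $|\psi(1) - s| \in J$ to obtain $\psi(1) \ge 1$.
\end{proof}

\begin{proposition} \label{functor}
The functor $\KK_*(\cdot\,; B)$ extends from $*$-homomorphisms to completely bounded homomorphisms of separable $C^*$-algebras.
\end{proposition}
\begin{proof}
As we can replace $B$ by $C_0(\R) \otimes B$, it suffices to treat $\KK_1$. The group $\KK_1(A;B)$ consists of the {\em semisplit} $*$-homomorphisms $A \rightarrow Q$, meaning those with a completely positive contractive lift to $M(J)$. They are taken modulo conjugation by unitaries of $Q$ and addition of those that lift to $*$-homomorphisms \cite[Sections 15.6, 15.7 and 17.6]{Blackadar}.

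Let $\phi : A \rightarrow A'$ be a completely bounded homomorphism and let $\tau : A' \rightarrow Q$ be semisplit. There is a $\tau^-$ such that $\tau \oplus \tau^-$ lifts to a $*$-homomorphism $\sigma : A' \rightarrow M_2(M(J))$. Apply Lemma \ref{unitarize} to $\sigma\phi$ and take the upper left corner. This gives a completely positive $\psi : A^+ \rightarrow M(J)$, with $s = \psi(1) \ge 1$, whose image in $Q$ is $s \cdot \tau\phi$. The map
\[
\tau' \: = \: s^{1/2} \: (\tau\phi) \: s^{-1/2} \: : \: A \rightarrow Q
\]
is multiplicative and has the completely positive contractive lift $s^{-1/2}\psi s^{-1/2}$. So $\tau\phi$ is similar in $Q$ to a semisplit $*$-homomorphism $\tau'$. We put $\phi^*\tau = [\tau']$.

By polar decomposition, two $*$-homomorphisms that are similar in $Q$ are unitarily equivalent in $Q$. Hence $[\tau']$ does not depend on the choices, is unchanged by conjugating $\tau$, and is additive in $\tau$. If $\tau$ lifts to a $*$-homomorphism, let $\tau^\infty$ be the image in $Q$ of the infinite repeat of the lift. Then $\tau \oplus \tau^\infty$ is unitarily equivalent to $\tau^\infty$, so $\phi^*\tau = 0$. Thus $\phi^*$ is defined on $\KK_1(A';B)$. Its description by similarity shows that it is functorial, and that it is the usual map when $\phi$ preserves adjoints.
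\end{proof}

Let $A$ be a separable $\Gamma$-$C^*$-algebra. A class $x \in \KK^\Gamma_0(\C;\C)$ acts on $\KK_*(A \rtimes_r \Gamma; B)$ by the Kasparov product with its reduced descent $j_r(1_A \otimes x)$ \cite{Kasparov}.

\begin{proposition} \label{action}
If $x$ has a representative that is homotopic to $1$ as a uniformly bounded cycle, then $x$ acts as the identity on $\KK_*(A \rtimes_r \Gamma; B)$.
\end{proposition}
\begin{proof}
We associate to each uniformly bounded cycle $(H,\pi,F)$ a self-map of this group. Suppose first that $F$ is unitary modulo compact operators. Then it also intertwines the operators $\pi(g)^*$ modulo compact operators. So it defines a class $[F] \in \KK_0(\cD;\C)$, where $\cD$ is the $C^*$-algebra generated by $\pi(\Gamma)$. Consider
\[
\phi_\pi : A \rtimes_r \Gamma \longrightarrow (A \rtimes_r \Gamma) \otimes_{\min} \cD, \qquad \phi_\pi \Big( \sum a_g \, g \Big) = \sum a_g \, g \otimes \pi(g).
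\]
Realize $A \rtimes_r \Gamma$ in a faithful regular representation on $H_A \otimes \ell^2(\Gamma)$. The operator $W(\zeta \otimes \delta_y \otimes \zeta') = \zeta \otimes \delta_y \otimes \pi(y)\zeta'$ is bounded and invertible, because $\pi$ is uniformly bounded. We have $\phi_\pi(b) = W (b \otimes 1) W^{-1}$. So $\phi_\pi$ is a completely bounded homomorphism, and Proposition \ref{functor} lets us define the map
\begin{equation} \label{selfmap}
\xi \: \longmapsto \: \phi_\pi^* (\xi \otimes [F]).
\end{equation}
If $\pi$ is unitary then $\phi_\pi$ is a $*$-homomorphism, and (\ref{selfmap}) is the product with the reduced descent of the cycle.

Suppose that we have a homotopy over $[0,1]$ whose operator is unitary modulo compact operators. Form $\cD$ from the representation $\pi$ on the whole Hilbert module. The evaluations $\operatorname{ev}_i : \cD \rightarrow \cD_i$ at the two ends satisfy $\phi_{\pi_i} = (1 \otimes \operatorname{ev}_i)\phi_\pi$ and $\operatorname{ev}_0^*[F_0] = \operatorname{ev}_1^*[F_1]$. By functoriality, the two ends give the same map (\ref{selfmap}).

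For a general cycle, choose a positive invertible $c$ on $H^+$ with $c \equiv |F|$. Replace $F$ by $Fc^{-1}$ and conjugate $\pi|_{H^+}$ by $c$. This reduces to the previous case. The choices of $c$ form a convex set, and the same replacement can be made on a Hilbert module. So (\ref{selfmap}) is defined for all cycles and is invariant under homotopy. For the cycle $1$ it is the identity.
\end{proof}

\section{K-homology of the cross-product algebra} \label{khom}

In this section we prove the main theorem. We again take $\Gamma$ to be hyperbolic.

We recall the properties of the $\gamma$-element \cite{KS}, \cite[Sections 7 and 8]{MN}. It is an idempotent in the commutative ring $\KK^\Gamma_0(\C;\C)$. It is a product $\beta \otimes_{\mathsf P} \alpha$, where ${\mathsf P}$ is a proper $\Gamma$-$C^*$-algebra, $\beta \in \KK^\Gamma(\C;{\mathsf P})$ and $\alpha \in \KK^\Gamma({\mathsf P};\C)$. We have $1_A \otimes \gamma = 1_A$ for every proper $A$. Finally, $\gamma \KK^\Gamma_*(A;B) \cong \RKK^\Gamma_*(\underline{E}\Gamma; A; B)$, where $\underline{E}\Gamma$ is the classifying space for proper actions. When $\Gamma$ acts trivially on $B$, we identify $\KK^\Gamma_*(A;B)$ with $\KK_*(A \rtimes_{\max} \Gamma; B)$ \cite[Section 20.2]{Blackadar}.

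\begin{theorem} \label{main}
Let $\Gamma$ be a hyperbolic group. \\
1. The element $\gamma$ has a representative that is homotopic to $1$ through uniformly bounded cycles. \\
2. For each separable $\Gamma$-$C^*$-algebra $A$ and each separable nuclear $C^*$-algebra $B$, the element $\gamma$ acts as the identity on $\KK_*(A \rtimes_r \Gamma; B)$. \\
3. For such $A$ and $B$, pullback to the maximal cross-product gives an isomorphism
\[
\KK_*(A \rtimes_r \Gamma; B) \: \cong \: \gamma \KK^\Gamma_*(A;B) \: \cong \: \RKK^\Gamma_*(\underline{E}\Gamma; A; B).
\]
\end{theorem}
\begin{proof}
We may assume that $\Gamma$ is infinite. Let $x \in \KK^\Gamma_0(\C;\C)$ be the class of $(H_1,\lambda,F_1)$. By Propositions \ref{path} and \ref{action}, parts 1 and 2 hold with $x$ in place of $\gamma$. We show that $x = \gamma$.

The maximal and reduced cross-products of a proper algebra coincide. Taking $A = {\mathsf P}$ and $B = \C$, we find that $x\alpha = \alpha$, and so $x\gamma = \gamma$. On the other hand, the action of $\Gamma$ on $\overline{\cR}$ is amenable, being proper on $\cR$ and amenable on $\Lambda$. By Tu's theorem \cite{Tu}, the unit of $\KK^\Gamma(C(\overline{\cR}); C(\overline{\cR}))$ then factors through a proper algebra. So $\gamma$ acts as the identity on $\KK^\Gamma_0(C(\overline{\cR});\C)$. By Proposition \ref{path}, $x$ comes from this group. Hence $x = x\gamma = \gamma$.

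Pullback from reduced to maximal cross-products commutes with descent. It is an isomorphism for the proper algebra $A \otimes {\mathsf P}$. By means of $\alpha$ and $\beta$, its restriction to the images of $\gamma$ for the algebra $A$ is a retract of that isomorphism, and so is an isomorphism itself. Part 3 now follows from part 2.
\end{proof}

\noindent
{\bf Remark : } The theorem also holds for any subgroup of a finite product of hyperbolic groups. The $\gamma$-element of such a group is the product of the pullbacks of the $\gamma$-elements of the factors. Each pullback is homotopic to $1$ through uniformly bounded cycles, which is the sense in which part 1 is to be read here. Proposition \ref{action} applies to each of them and gives parts 2 and 3. \\

Write $\K^*(A) = \KK_*(A;\C)$. The {\em index} of a class in $\K^0(C^*_r\Gamma)$ is its pairing with the unit. Let $\chi(\Gamma)$ denote the Euler characteristic.

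\begin{corollary} \label{limitset}
Let $\Gamma$ be a torsion-free nonelementary hyperbolic group. Then $\K^*(C^*_r\Gamma) \cong \K^*(B\Gamma)$. Each class in $\K^1(C^*_r\Gamma)$ is the restriction of a class in $\K^1(C(\Lambda) \rtimes \Gamma)$. A class $\xi \in \K^0(C^*_r\Gamma)$ is the restriction of a class in $\K^0(C(\Lambda) \rtimes \Gamma)$ if and only if $\chi(\Gamma) \cdot \operatorname{index}(\xi) = 0$.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{main}.3 with $A = B = \C$. The Gysin sequence of Emerson and Nica \cite{EN} is the exact sequence
\begin{multline*}
0 \rightarrow \K_1(B\Gamma) \rightarrow \K^0(C(\Lambda) \rtimes \Gamma) \rightarrow \gamma\K^0(C^*_r\Gamma) \rightarrow \K_0(B\Gamma) \\
\rightarrow \K^1(C(\Lambda) \rtimes \Gamma) \rightarrow \gamma\K^1(C^*_r\Gamma) \rightarrow 0,
\end{multline*}
in which the maps to $\gamma\K^i(C^*_r\Gamma)$ are restrictions and the map to $\K_0(B\Gamma)$ sends $\xi$ to $\chi(\Gamma) \operatorname{index}(\xi) \, [\mathrm{pt}]$. By Theorem \ref{main}.2, the factors of $\gamma$ can be deleted.
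\end{proof}

\begin{corollary} \label{uct}
If $\Gamma$ is hyperbolic and $B$ is separable and nuclear then there is an exact sequence
\begin{multline*}
0 \rightarrow \Ext(\K_{*}(C^*_r\Gamma), \K_{*+1}(B)) \rightarrow \KK_0(C^*_r\Gamma; B) \\
\rightarrow \Hom(\K_*(C^*_r\Gamma), \K_*(B)) \rightarrow 0.
\end{multline*}
\end{corollary}
\begin{proof}
By \cite[Sections 8 and 9]{MN}, the image of the idempotent $j_r(\gamma)$ is a direct summand of $C^*_r\Gamma$, in the KK-category, that satisfies the universal coefficient theorem. It has the same K-theory as $C^*_r\Gamma$ by \cite{Lafforgue,MY}, and the same groups $\KK_*(\cdot\,;B)$ by Theorem \ref{main}.2.
\end{proof}

\noindent
{\bf Remark : } If $\Gamma$ is a cocompact lattice in $\operatorname{Sp}(n,1)$, $n \ge 2$, then $j_r(\gamma) \neq 1$ \cite{Skandalis}. So Theorem \ref{main}.2 fails for $A = \C$ and $B = C^*_r\Gamma$. In this case the image of $1 - j_r(\gamma)$ is a separable $C^*$-algebra that is not KK-contractible, although its K-theory vanishes and so do its KK-groups into all separable nuclear algebras.

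\section{$p$-summability} \label{summ}

In this section we show that the K-homology of $C^*_r\Gamma$ is uniformly summable. For the image of $\gamma$, this was known when $\Gamma$ is torsion-free and $\Lambda$ has a continuous self-map without fixed points \cite{EN,CP}. We give a direct argument that does not need these assumptions. The constants $v$ and $\epsilon$ are those of Section \ref{splines}.

\begin{theorem} \label{summable}
Let $\Gamma$ be an infinite hyperbolic group and let $p > \max\{2, v/\epsilon\}$. Each class in $\K^*(C^*_r\Gamma)$ is represented by a Fredholm module whose operator $G_0$ is self-adjoint, with $G_0^2 - 1$ of finite rank and $[G_0, g]$ in the Schatten ideal ${\mathcal L}^p$ for all $g \in \Gamma$.
\end{theorem}
\begin{proof}
Since $\rho_e - \rho_g$ decays, the entries of $d_T - \lambda(g)d_T\lambda(g)^{-1}$ at simplices containing $x$ are $O(e^{-\epsilon|x|})$. So this operator is in ${\mathcal L}^p$. As $d_T + d_T^*$ is Fredholm, the holomorphic functional calculus gives $[F_1, \lambda(g)] \in {\mathcal L}^p$.

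Let $(H,\omega,F)$, with $F = F^*$, be a graded cycle for the image $\xi \in \KK^\Gamma_*(\C;\C)$ of the given class. In the odd case it carries a Clifford generator, which all of the following constructions respect. The representation $\lambda \otimes \omega$ on $H_1 \widehat\otimes H$ is contained in a multiple of the regular representation. By Theorem \ref{main}.3, it suffices to find a suitable operator on this space that represents $\gamma\xi = \xi$.

For a homogeneous operator $X$ on $H$, let $\widetilde X$ act on the summand of $H_1 \widehat\otimes H$ belonging to a simplex $\sigma$ as the average of $1 \widehat\otimes \omega(x) X \omega(x)^{-1}$ over the vertices $x$ of $\sigma$. Then $\widetilde X$ commutes with $\Gamma$. Let $u$ run through an approximate unit of even finite-rank positive contractions on $H$ that is quasicentral for $F$ and $\omega(\Gamma)$. We use graded commutators. The operators
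\[
[\widetilde u, \widetilde F], \qquad (1 - \widetilde u)(\widetilde F^2 - 1), \qquad [\widetilde u, Y \widehat\otimes 1], \qquad (1 - \widetilde u)[\widetilde F, Y \widehat\otimes 1]
\]
tend to zero in norm when $Y = d_T + d_T^*$. This is because there are finitely many orbits of pairs of incident simplices, and the operators $F^2 - 1$ and $\omega(x)F\omega(x)^{-1} - F$ are compact. Approximating the sign function by odd polynomials on the spectrum gives the same conclusion for $Y = F_1$. From now on we write $F_1$ for $F_1 \widehat\otimes 1$. Put
\[
G \: = \: (1 - \widetilde u)^{1/4} \: \widetilde F \: (1 - \widetilde u)^{1/4} \: + \: \widetilde u^{1/4} \: F_1 \: \widetilde u^{1/4}.
\]
Up to errors that tend to zero in norm, $G^2 = 1 - \widetilde u(1 - F_1^2)$ and $[G, F_1] = 2\widetilde u^{1/4} F_1^2 \widetilde u^{1/4} \ge 0$.

For fixed $u$, the diagonal blocks of $\widetilde u$ have uniformly bounded rank. So the map $k \mapsto \widetilde u^{1/4} (k \widehat\otimes 1)$ is bounded for the Hilbert-Schmidt norms as well as for the operator norms. It therefore preserves compactness and, by interpolation, membership in ${\mathcal L}^p$. It follows that $\widetilde u(1 - F_1^2)$ is compact and that $[G,g] = \widetilde u^{1/4}[F_1,g]\widetilde u^{1/4} \in {\mathcal L}^p$. Fix $u$ so far out that $G$ is Fredholm and that $G_0 = \sign(G)$ satisfies $[G_0, F_1] \ge -1$ in the Calkin algebra. Then $G_0$ has the required summability.

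It remains to identify its class. Since the blocks of $\widetilde u$ have finite rank and the blocks of $\widetilde F$ are compact perturbations of $1 \widehat\otimes F$, the operator $G$ is an $F$-connection. So is $G_0$. By the construction of the Kasparov product \cite{Kasparov}, \cite[Section 18.4]{Blackadar}, the class $\gamma\xi$ is represented by an operator
\[
G_1 \: = \: M^{1/2} F_1 + (1-M)^{1/2} G_0,
\]
where $0 \le M \le 1$ and $M$ commutes with $F_1$, $G_0$ and $\Gamma$ modulo compact operators. In the Calkin algebra,
\[
[G_0, G_1] \: = \: M^{1/2}[G_0, F_1] + 2(1-M)^{1/2} \: \ge \: -1.
\]
Hence $((1-s)G_0 + sG_1)^2 \ge (1-s)^2 + s^2 - s(1-s) \ge \frac14$ there, for $0 \le s \le 1$. After normalization, this segment is an operator homotopy from $G_0$ to $G_1$.
\end{proof}

\end{document}
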